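\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title[Global attraction to the Kolmogorov--Zakharov spectrum]{Global Attraction to the Kolmogorov--Zakharov Spectrum for the 3-Wave Kinetic Equation of Two-Dimensional Acoustic Turbulence}
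\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kolmogorov--Zakharov cascade is a global attractor for the isotropic $3$-wave kinetic equation of two-dimensional sound. For every finite source injecting energy at a rate $0<P<\infty$, there is exactly one stationary solution. Its tail is $\pi^{-1}\sqrt P\,\omega^{-3}$, and every finite-energy solution converges to it. No smallness is assumed. The cascade fills the frequencies up to $\exp(\pi\sqrt P\,t+o(t))$. We also prove that weak solutions are unique and lose no energy, and we find the asymptotic shape of the freely decaying spectrum. The proofs rest on an exact reformulation of the equation as a nonlocal conservation law, and on a family of entropies minimized by the flux-carrying state.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory describes a large system of weakly interacting waves by a kinetic equation for its spectrum. We refer to \cite{ZLF,Naz} for the physical theory, and to \cite{DH} for a rigorous derivation in the case of the cubic Schr\"odinger equation. The central prediction concerns driven systems. When energy is injected at a rate $P$, the spectrum should forget its initial state and settle, at high frequencies, on a universal power law that carries the flux $P$. This is the Kolmogorov--Zakharov (KZ) spectrum. A classical computation shows that the KZ spectra solve the kinetic equation. It does not show that the dynamics produces them.

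We study this question for the isotropic $3$-wave kinetic equation with a source $S\ge0$,
\begin{equation}\label{eq:main}
\partial_tf=\mathcal Q[f]+S,\qquad f(0)=f_0,
\end{equation}
where, with $f_j=f(\omega_j)$,
\begin{equation*}
\begin{aligned}
\mathcal Q[f](\omega)={}&\iint_{[0,\infty)^2}\delta(\omega-\omega_1-\omega_2)\,U(\omega_1)U(\omega_2)\,(f_1f_2-ff_1-ff_2)\dd\omega_1\dd\omega_2\\
&-2\iint_{[0,\infty)^2}\delta(\omega_2-\omega-\omega_1)\,U(\omega_1)U(\omega_2)\,(ff_1-f_1f_2-ff_2)\dd\omega_1\dd\omega_2 .
\end{aligned}
\end{equation*}
The weight $U(\omega)=\omega^{d-1}$ describes weakly dispersive sound in dimension $d$. Throughout the paper $d=2$, so that
\[
U(\omega)=\omega .
\]
This is one of the canonical models of \cite{ZLF}; see also \cite{GKLN}. Its KZ spectrum is
\begin{equation}\label{eq:KZ}
f_{\mathrm{KZ}}(\omega)=\frac{\sqrt P}{\pi}\,\omega^{-3}.
\end{equation}

Our starting point is the work of Staffilani and Tran \cite{ST} on the case $S=0$. For a class of weights that includes $U(\omega)=\omega$, they found a family of convex entropies, constructed global weak solutions, and proved that these tend to zero in $L^1_{\mathrm{loc}}$. They leave open whether the solutions are unique and whether energy escapes to infinity in finite time, and they point out that the KZ spectra lie outside their framework. For $d=3$, the escape of energy to infinity was proved by Soffer and Tran \cite{SoT}. For a $3$-wave equation with exponentially regularized kernel, unique global strong solutions were constructed in \cite{HST}.

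The stability results for KZ spectra that we know of are perturbative. The linearization of \eqref{eq:main} at \eqref{eq:KZ} was analyzed by Falkovich and Shafarenko \cite{FS1} and recently by Costa, Krstulovic and Nazarenko \cite{CKN}. A general linear theory is due to Balk and Zakharov \cite{BZ}. For the $4$-wave equation, Escobedo, Mischler and Vel\'azquez \cite{EMV} constructed the fundamental solution of the linearization at a KZ spectrum, and Collot, Dietert and Germain \cite{CDG} constructed stationary solutions near that spectrum under small forcing. The latter authors asked whether forced solutions converge to a stationary state. Wang \cite{Wang} proved this for small forces and for data close to the KZ spectrum. The formation of KZ spectra from general data has been studied by scaling arguments and simulations \cite{FS2,ZLF}.

In this paper we prove the KZ scenario for \eqref{eq:main} with sources and initial data of any size. To our knowledge, no earlier theorem shows that a forced wave kinetic equation converges to its KZ state from arbitrary data. We also determine how fast the cascade spreads. For $U(\omega)=\omega$ we answer the two questions left open in \cite{ST}, and we sharpen the relaxation to zero into an exact asymptotic profile.

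The main observation is that the collision operator becomes a perfect square under the cosine transform. In the logarithmic frequency $\xi$, this turns \eqref{eq:main}, without approximation, into
\begin{equation}\label{eq:intro}
\partial_t\rho+\cL\big(\rho^2-\rho_*^2\big)=0,\qquad \cL\text{ with symbol }\ \ell(\tau)=\frac1\pi(\tau+2i)\tanh\frac{\pi\tau}2 .
\end{equation}
Here $\rho$ is a smoothed energy density and $\rho_*$ is determined by $S$. Up to normalization, $\ell$ is the Mellin function of the linearized problem in \cite{FS1,CKN}. The new point is that it governs the nonlinear equation. The real part of $\ell$ is positive on a strip below the real axis, and this yields an H-theorem for the state $\rho_*$, which is far from thermal equilibrium. Since $\ell(\tau)\sim i\tau$ at the origin, \eqref{eq:intro} resembles the Burgers equation on large scales.

Several ideas come from other subjects. Transform methods are classical for Maxwell molecules \cite{Bob} and for solvable coagulation kernels \cite{MP}. The square-root formula for our stationary state also appears in Takayasu's mean-field model of aggregation with signed injection \cite{Tak}. Burgers asymptotics in a logarithmic variable were derived formally for coagulation kernels of homogeneity one in \cite{vDE,HNV}. Section~\ref{sec:front} combines the relative entropy method \cite{Daf} with the div--curl pairing of mass and entropy \cite{Tar}, and uses a single convex entropy in the spirit of \cite{DOW}.

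The factorization is specific to $U(\omega)=\omega$. We do not treat $d=3$, the other weights of \cite{ST}, or equations with a damping term.

\section{Settings and main results}

All measures are nonnegative Radon measures on $(0,\infty)$ unless stated otherwise. We write $|\nu|$ for the total mass of $\nu$. Vague convergence is tested on $C_c$, and narrow convergence on bounded continuous functions. The standing assumptions are
\begin{equation}\label{eq:ass}
E_0:=\int\omega^2\dd f_0<\infty,\qquad |S|<\infty,\qquad P:=\int\omega^2\dd S<\infty .
\end{equation}
We call $g=\omega f$ the wave action spectrum and $E(t)=\int\omega^2\dd f(t)$ the energy. Test functions are extended by $\psi(0)=0$, and we set
\[
\Delta_\psi(x,y):=\psi(x+y)+\psi(|x-y|)-2\psi(x)-2\psi(y).
\]
If $\psi\in C^2([0,\infty))$ and $\psi(0)=\psi'(0)=0$, Taylor's formula gives
\begin{equation}\label{eq:Delta}
|\Delta_\psi(x,y)|\le C\|\psi\|_{W^{2,\infty}}\min(x,1)\min(y,1).
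\end{equation}

\begin{definition}
A \emph{weak solution} of \eqref{eq:main} is a vaguely continuous family of measures $(f(t))_{t\ge0}$, with locally bounded energy, such that for all $\psi\in C_c^2((0,\infty))$ and $t\ge0$,
\begin{equation}\label{eq:weak}
\int\psi\dd f(t)=\int\psi\dd f_0+t\int\psi\dd S+\int_0^t\!\!\iint\Delta_\psi(x,y)\,g(s,\mathrm dx)\,g(s,\mathrm dy)\dd s .
\end{equation}
A \emph{stationary solution} is a measure $f$ with $\int\min(\omega,\omega^2)\dd f<\infty$ such that $\iint\Delta_\psi\dd g\dd g+\int\psi\dd S=0$ for the same $\psi$.
\end{definition}

For $S=0$ and $\psi=\omega\varphi$, \eqref{eq:weak} is the weak formulation of \cite{ST}. The solutions constructed there for $U(\omega)=\omega$ have energy at most $E_0$, so they are weak solutions in our sense.

\begin{theorem}\label{thm:wp}
Under \eqref{eq:ass}, equation \eqref{eq:main} has exactly one weak solution. It satisfies $E(t)=E_0+Pt$ for all $t\ge0$.
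\end{theorem}

To state the main result, define for $k>0$
\[
v(t,k):=\int(1-\cos k\omega)\,g(t,\mathrm d\omega),\qquad
\sigma(k):=\int(1-\cos k\omega)\dd S,\qquad v_*:=\sqrt{\sigma/2}.
\]
Let $a_n>0$ be given by $1-\sqrt{1-z}=\sum_{n\ge1}a_nz^n$. For $S\ne0$, let $p_n$ be the restriction to $(0,\infty)$ of the law of $|\pm X_1\pm\dots\pm X_n|$. Here the $X_j$ have law $S/|S|$, the signs are fair, and all are independent.

\begin{theorem}\label{thm:KZ}
Assume \eqref{eq:ass} and $S\neq0$, and let $f$ be the weak solution of \eqref{eq:main}.
\begin{enumerate}
\item[(i)] There is exactly one stationary solution, namely $f_*=g_*/\omega$ with
\[
g_*=\sqrt{|S|/2}\,\sum_{n\ge1}a_np_n .
\]
It has the KZ tail: for every $\lambda>1$,
\[
\lim_{R\to\infty}\int_{[R,\lambda R]}\omega^2\dd f_*=\frac{\sqrt P}\pi\log\lambda .
\]
If $S$ has a density in $C_c^\infty((0,\infty))$, then $f_*(\omega)=\pi^{-1}\sqrt P\,\omega^{-3}+O(\omega^{-5})$ as $\omega\to\infty$.
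\item[(ii)] $f(t)\to f_*$ vaguely as $t\to\infty$.
\item[(iii)] Suppose that $\int\omega\dd f_0<\infty$, and let $2<p<4$. Then
\[
\cH_p(t):=\int_0^\infty(v-v_*)^2(v+2v_*)\,\frac{\mathrm dk}{k^p}
\]
satisfies, for some $c_p>0$ and some $C=C(p,f_0,S)$,
\[
\ddt\cH_p\le-c_p\int_0^\infty(v^2-v_*^2)^2\,\frac{\mathrm dk}{k^{p+1}},\qquad \cH_p(t)\le C(1+t)^{-\frac32(p-2)} .
\]
\item[(iv)] Suppose that $\omega f_0$ and $S$ are bounded functions and that $S$ has bounded support. Then
\[
\lim_{t\to\infty}\int_0^\infty\omega\,|f(t,\omega)-f_*(\omega)|\dd\omega=0 .
\]
\end{enumerate}
\end{theorem}

The state $f_*$ has infinite energy, so it can only be reached behind a front that moves to infinite frequency. The next theorem locates this front. It is stated for the energy per unit of $\log\omega$ in a band of fixed ratio $\lambda>1$,
\[
\mathcal E_\lambda(t,R):=\frac1{\log\lambda}\int_{[R,\lambda R]}\omega^2\dd f(t).
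\]

\begin{theorem}\label{thm:front}
Assume \eqref{eq:ass}, and let $\lambda>1$.
\begin{enumerate}
\item[(i)] If $S\ne0$, then
\[
\lim_{t\to\infty}\frac1t\int_0^\infty\Big|\mathcal E_\lambda(t,R)-\frac{\sqrt P}\pi\,\one_{\{0<\log R<\pi\sqrt P\,t\}}\Big|\,\frac{\mathrm dR}R=0 .
\]
\item[(ii)] If $S=0$, then
\[
\lim_{t\to\infty}\int_0^\infty\Big|\mathcal E_\lambda(t,R)-\frac{\log R}{2\pi^2t}\,\one_{\{0<\log R<2\pi\sqrt{E_0t}\}}\Big|\,\frac{\mathrm dR}R=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In case (i), all but $o(t)$ of the energy $E_0+Pt$ is distributed according to \eqref{eq:KZ} on the range $1<\omega<e^{\pi\sqrt Pt}$. In case (ii), the theorem explains the relaxation to zero proved in \cite{ST}. No energy is lost at any finite time. It spreads over $1<\omega<e^{2\pi\sqrt{E_0t}}$, where the band-averaged spectrum is $\omega^{-3}\log\omega/(2\pi^2t)$. This profile depends on $f_0$ only through $E_0$.
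\end{remark}

\section{A conservation law in logarithmic frequency}\label{sec:law}

\subsection{The cosine transform}
For bounded $\phi\in C^2((0,\infty))$, put
\[
[\phi]:=\sup_{x>0}\big(|x\phi'(x)|+|x^2\phi''(x)|\big),\qquad K_\phi(x,y):=\frac{\Delta_{\omega^2\phi}(x,y)}{xy}.
\]

\begin{lemma}\label{lem:K}
The function $K_\phi$ is continuous on $(0,\infty)^2$, and $|K_\phi|\le C[\phi]$.
\end{lemma}

\begin{proof}
Continuity is clear. Let $y\le x$. Since $\Delta_{\omega^2}=0$, we may subtract a constant from $\phi$ and assume that $\phi(x)=0$. Then $|\phi(r)|\le[\phi]\,|\log(r/x)|$, so $\psi=\omega^2\phi$ satisfies $|\psi''(r)|\le C[\phi](1+|\log(r/x)|)$. Hence
\[
|\psi(x+y)+\psi(x-y)-2\psi(x)|\le y\int_{x-y}^{x+y}|\psi''|\le C[\phi]\,y^2 .
\]
Finally, $|\psi(y)|\le[\phi]\,y^2\log(x/y)\le[\phi]\,xy$.
\end{proof}

In terms of $\mathsf e=\omega^2f$, the weak formulation reads
\begin{equation}\label{eq:weake}
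\int\phi\dd\mathsf e(t)=\int\phi\dd\mathsf e(0)+t\int\phi\,\omega^2\dd S+\int_0^t\!\!\iint K_\phi\dd\mathsf e(s)\dd\mathsf e(s)\dd s .
\end{equation}

\begin{lemma}\label{lem:cos}
Every weak solution satisfies $E(t)=E_0+Pt$, and $\mathsf e(t)$ is narrowly continuous. The function $u(t,k):=\int(1-\cos k\omega)\dd f(t)$ satisfies
\begin{equation}\label{eq:u}
\partial_tu=\sigma-2v^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\zeta\in C_c^\infty((-2,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Let $\phi$ be bounded with $[\phi]<\infty$. We apply \eqref{eq:weake} to $\phi(x)\zeta(L^{-1}\log x)$ and let $L\to\infty$. By Lemma~\ref{lem:K} and dominated convergence, \eqref{eq:weake} holds for $\phi$.

The choice $\phi=1$ gives the energy identity. Together with vague continuity, this gives narrow continuity. The choice $\phi=(1-\cos kx)/x^2$ gives \eqref{eq:u}, because
\begin{equation}\label{eq:square}
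\Delta_{1-\cos k\omega}(x,y)=-2(1-\cos kx)(1-\cos ky).\qedhere
\end{equation}
\end{proof}

We will also use the inversion formula
\begin{equation}\label{eq:inv}
\psi(x)=\int_0^\infty(1-\cos kx)\,\check\psi(k)\dd k,\qquad\check\psi(k):=-\frac2\pi\int_0^\infty\psi(x)\cos kx\dd x ,
\end{equation}
valid for $\psi\in C_c^2((0,\infty))$. The function $\check\psi$ is integrable, and it decays rapidly if $\psi$ is smooth. In particular, $u$ determines $f$ and $v$ determines $g$.

\subsection{The operator $\cL$}
We use the convention $\widehat F(\tau)=\int e^{-i\tau\xi}F(\xi)\dd\xi$, and primes denote derivatives in $\xi$. Let $\cT$, $\cD$ and $\cL=\cT+\cD$ be the Fourier multipliers with symbols
\[
\frac{2i}\pi\tanh\frac{\pi\tau}2,\qquad\frac\tau\pi\tanh\frac{\pi\tau}2,\qquad\ell(\tau).
\]
Each symbol is $i\tau$ times a bounded function. These operators therefore map any $F$ with $F'\in L^2(\R)$ into $L^2(\R)$. Write
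\[
F_h:=F(\cdot+h),\qquad\delta_hF:=F_h-F,\qquad\kappa(h):=\frac{\cosh h}{\sinh^2h}\ge\frac1{|\sinh h|}.
\]
The identity $\int_\R\sin(\tau h)/\sinh h\dd h=\pi\tanh(\pi\tau/2)$ and one integration by parts give, for $F'\in L^2$ and $G\in H^1$,
\begin{equation}\label{eq:kernels}
\cT F=\frac2{\pi^2}\int_\R\frac{\delta_hF}{\sinh h}\dd h,\qquad
\langle G,\cD F\rangle=\frac1{2\pi^2}\iint\kappa(h)\,\delta_hF\,\delta_hG\dd\xi\dd h .
\end{equation}
We set $D[F]:=\frac1{2\pi^2}\iint\kappa(h)(\delta_hF)^2\dd\xi\dd h$. Comparing symbols, we find
\begin{equation}\label{eq:Dbounds}
\|\cT F\|_2^2\le2D[F],\qquad\|\delta_hF\|_2^2\le C(1+h^2)D[F].
\end{equation}

\subsection{Logarithmic variables}
Define
\[
A(z):=2e^{-2z}(1-\cos e^z),\qquad B(z):=\frac2\pi e^{-z}(1-\cos e^z).
\]
To a finite nonnegative measure $\mu$ on $\R$ of mass $M$ we associate
\[
\Phi(\xi):=\int A(z-\xi)\,\mu(\mathrm dz),\qquad\rho(\xi):=\int B(z-\xi)\,\mu(\mathrm dz),\qquad\Theta(\xi):=\int_{-\infty}^\xi\rho .
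\]

\begin{lemma}\label{lem:log}
The following hold, with universal constants.
\begin{enumerate}
\item[(a)] $0\le\Phi\le M$, $\Phi(-\infty)=0$, $\Phi(+\infty)=M$, $\rho\ge0$, $\int\rho=M$, and $\|\rho\|_\infty+\|\rho'\|_\infty\le CM$.
\item[(b)] $\mu([\xi-1,\xi+1])\le C\rho(\xi)$. Moreover $\|\Phi'\|_q\le C\|\rho\|_q$ for $1\le q\le\infty$, and
\[
\|\Phi-\Theta\|_\infty\le C\|\rho\|_\infty,\qquad\|\rho\|_\infty\le C\|\rho\|_3 .
\]
\item[(c)] $\rho=\cL\Phi$, and $\widehat B$ has no real zero. If $0<a<1$ and $\int e^{-az}\mu(\mathrm dz)<\infty$, then $e^{-a\xi}(\Phi+|\Phi'|+\rho)\in L^1\cap L^\infty$ and $\widehat\rho(\tau-ia)=\ell(\tau-ia)\widehat\Phi(\tau-ia)$.
\item[(d)] $\|\rho\|_\infty^7\le C\,\|\rho\|_3^3\,D[\rho^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $0\le A\le1$, $A(-\infty)=1$, $A(+\infty)=0$, $B\ge0$ and $\int B=1$. The functions $B$ and $B'$ are bounded.

(b) The first bound holds because $B>0$ on $[-1,1]$. It implies
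\[
\int e^{-|z-\xi|}\mu(\mathrm dz)\le C\int e^{-|z-\xi|}\rho(z)\dd z .
\]
The other bounds follow, since $B$, $A'$ and $A(z)-\int_z^\infty B$ are all $O(e^{-|z|})$.

(c) The integrability statements follow from the decay of $A$, $A'$ and $B$. By linearity and translation invariance, it suffices to prove the rest for $\mu=\delta_0$. For $-2<\operatorname{Re}s<0$,
\[
I(s):=\int_0^\infty(1-\cos y)\,y^{s-1}\dd y=-\Gamma(s)\cos\frac{\pi s}2 .
\]
For $-1<\operatorname{Im}\tau<0$, the substitution $y=e^{-\xi}$ gives $\widehat\rho(\tau)=\frac2\pi I(-1+i\tau)$ and $\widehat\Phi(\tau)=2I(-2+i\tau)$. With $s=-1+i\tau$, their ratio is $\frac1\pi(s-1)\cot\frac{\pi s}2=\ell(\tau)$. Since $\widehat{\Phi'}=i\tau\widehat\Phi$, letting $\operatorname{Im}\tau\uparrow0$ gives $\rho=\cL\Phi$. Finally, $I$ does not vanish on $\operatorname{Re}s=-1$.

(d) Assume $\mu\ne0$. Some interval $[z_0,z_0+1]$ has $\mu$-measure at least $\|\rho\|_\infty/C$. By (b), the numbers $b_j:=\int_{z_0+j}^{z_0+j+1}\rho^2$ satisfy $b_0\ge\|\rho\|_\infty^2/C$. Also $\sum_jb_j^{3/2}\le\|\rho\|_3^3$. The first $J\ge1$ with $b_J\le b_0/2$ therefore obeys $J\le C\|\rho\|_3^3\,b_0^{-3/2}$. By the Cauchy--Schwarz inequality and \eqref{eq:Dbounds},
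\[
\frac{b_0^2}4\le J\sum_j(b_{j+1}-b_j)^2\le J\,\|\delta_1(\rho^2)\|_2^2\le CJ\,D[\rho^2].
\]
Hence $b_0^{7/2}\le C\|\rho\|_3^3D[\rho^2]$.
\end{proof}

Now let $f$ be a weak solution. Let $\mu(t)$ be the image of $\pi^2\omega^2f(t)$ under $z=\log\omega$, and let $\Phi,\rho,\Theta,M$ be associated with $\mu(t)$. Let $\Sigma$ be the function $\Phi$ associated in the same way with $S$. With $k=e^{-\xi}$ and
\[
c:=\pi\sqrt P ,
\]
we have
\[
\Phi=\frac{2\pi^2u}{k^2},\qquad\rho=\frac{2\pi v}k,\qquad\Sigma=\frac{2\pi^2\sigma}{k^2},\qquad M(t)=\pi^2E_0+c^2t .
\]
Moreover $0\le\Sigma\le\min(c^2,Ce^{2\xi})$ and $\Sigma(+\infty)=c^2$. We set
\[
\rho_*:=\sqrt\Sigma=\frac{2\pi v_*}k,\qquad w:=\rho^2-\rho_*^2 .
\]
By Lemma~\ref{lem:log}, $|w'|\le CM\rho+|\Sigma'|$. Thus $w$ is bounded in $L^\infty$ and $w'$ is bounded in $L^2$, locally uniformly in time. Equation \eqref{eq:u} and Lemma~\ref{lem:log}(c) give
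\begin{equation}\label{eq:law}
\partial_t\Phi=-w,\qquad\partial_t\rho=-\cL w .
\end{equation}
In particular, $\rho$ is locally Lipschitz in time with values in $L^2$. This justifies the chain rule below. All differential identities and inequalities in $t$ concern locally Lipschitz functions and hold almost everywhere.

\section{Entropy structures}\label{sec:entropy}

The relative entropy density is
\[
\eta:=\tfrac13(\rho-\rho_*)^2(\rho+2\rho_*)=\tfrac13\rho^3-\rho_*^2\rho+\tfrac23\rho_*^3 .
\]
It satisfies
\begin{equation}\label{eq:eta}
\partial_t\eta=-w\,\cL w,\qquad\tfrac13|\rho-\rho_*|^3\le\eta\le|w|^{3/2},\qquad\rho\,\eta\le\tfrac12w^2 .
\end{equation}
We integrate $\eta$ against three kinds of weights.

\subsection{Power weights}

\begin{proposition}\label{prop:power}
If $\int\omega\dd f_0<\infty$, then the conclusions of Theorem~\ref{thm:KZ}(iii) hold.
\end{proposition}

\begin{proof}
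Put $a=2-p/2\in(0,1)$. Then $\cH_p$ is a constant multiple of $H_a:=\int e^{-2a\xi}\eta\dd\xi$. Likewise, $\int(v^2-v_*^2)^2k^{-p-1}\dd k$ is a constant multiple of $\|V\|_2^2$, where $V:=e^{-a\xi}w$.

\step{Step 1: The entropy inequality.}
By \eqref{eq:u}, $u(t)\le u(0)+t\sigma$. Integrating against $k^{-2}\dd k$, we get $\int\omega\dd f(t)\le\int\omega\dd f_0+t\int\omega\dd S$. So Lemma~\ref{lem:log}(c) applies to $\mu(t)$, and also to the source. It shows that $V$ is bounded in $H^1$, locally in time. It also shows that $\partial_t(e^{-a\xi}\rho)$ has Fourier transform $-\ell(\tau-ia)\widehat V(\tau)$. Since $e^{-2a\xi}\partial_t\eta=V\,\partial_t(e^{-a\xi}\rho)$, we obtain
\[
\ddt H_a=-\frac1{2\pi}\int\operatorname{Re}\ell(\tau-ia)\,|\widehat V(\tau)|^2\dd\tau .
\]
A direct computation gives
\[
\operatorname{Re}\ell(\tau-ia)=\frac{(2-a)\sin\pi a+\tau\sinh\pi\tau}{\pi(\cos\pi a+\cosh\pi\tau)} ,
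\]
which has a positive infimum over $\tau\in\R$. This proves the first inequality.

\step{Step 2: The rate.}
Since $v(0,\cdot)$ is bounded, $\eta(0,\xi)\le C\min(1,e^{3\xi})$. Letting $a\uparrow1$ in $H_a(t)\le H_a(0)$ and using Fatou's lemma, we find $\sup_t\int e^{-2\xi}\eta\dd\xi<\infty$. We split $H_a$ at $\xi=-L$ and use \eqref{eq:eta} and H\"older's inequality. For every $L\in\R$,
\[
H_a\le Ce^{-2(1-a)L}+Ce^{aL/2}\|V\|_2^{3/2}.
\]
When $H_a>0$, we choose $L$ so that the first term equals $H_a/2$. This gives $\|V\|_2^2\ge C^{-1}H_a^{1+1/(3(1-a))}$. By Step 1, $H_a(t)\le C(1+t)^{-3(1-a)}$.
\end{proof}

\subsection{Bounded weights}
To reach all finite-energy data, we need weights that remain bounded at low frequency. Let $W\ge0$ satisfy $W'\in L^1\cap L^\infty$ and $Ww\in L^1$. Then $Ww\in H^1$. We use \eqref{eq:kernels} and symmetrize the $\cT$ term under $(\xi,h)\mapsto(\xi+h,-h)$, first on $|h|>\eps$. The result is
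\begin{equation}\label{eq:form}
\langle Ww,\cL w\rangle=\frac1{2\pi^2}\iint\Big[\kappa(h)\,\delta_hw\,\delta_h(Ww)-2\,\frac{\delta_hW}{\sinh h}\,w\,w_h\Big]\dd\xi\dd h .
\end{equation}

\begin{proposition}\label{prop:bounded}
Let $0<\theta\le\frac18$, $L\in\R$ and $W=W_{\theta,L}:=(1+e^{\theta(\xi+L)})^{-1}$. There is a continuous function $\gamma>0$ on $\R$ such that every weak solution satisfies
\[
\ddt\int W\eta\dd\xi\le-\int\gamma\,w^2\dd\xi .
\]
\end{proposition}

\begin{proof}
The left side equals $-\langle Ww,\cL w\rangle$. Put $V:=W^{1/2}w\in H^1$ and $r:=\frac12\log(W/W_h)$. Then $r$ has the sign of $h$, and $|r|\le|h|/16$. The integrand in \eqref{eq:form} equals $\kappa(\delta_hV)^2+2\beta VV_h$, where
\[
\beta:=\frac{2\sinh r}{\sinh h}-\kappa(h)(\cosh r-1)=\frac{\sinh r}{\sinh h}\Big(2-\frac{\tanh(r/2)}{\tanh h}\Big).
\]
Thus $0<\beta\le\bar\beta(h):=2\sinh(h/16)/\sinh h$. Also, $\beta$ is invariant under $(\xi,h)\mapsto(\xi+h,-h)$. Since $2VV_h=V^2+V_h^2-(\delta_hV)^2$, we get
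\[
2\pi^2\langle Ww,\cL w\rangle\ge\int(\kappa-\bar\beta)(h)\,\|\delta_hV\|_2^2\dd h+2\iint\beta V^2\dd\xi\dd h .
\]
We claim that the first integral is nonnegative. Indeed, $\|\delta_{2h}V\|_2\le2\|\delta_hV\|_2$, so
\[
\int\bar\beta(h)\|\delta_hV\|_2^2\dd h\le\int8\bar\beta(2h)\|\delta_hV\|_2^2\dd h,\qquad
8\bar\beta(2h)=\frac{16\sinh(h/8)}{\sinh2h}\le\frac1{\cosh h}\le\kappa(h).
\]
The proposition follows with $\gamma(\xi)=\pi^{-2}W(\xi)\int\beta(\xi,h)\dd h$.
\end{proof}

\subsection{Weights that move with the energy}
The next estimate is used only for Theorem~\ref{thm:front}. We set
\[
X:=\int\rho^6\dd\xi+c^4\int\rho^2\dd\xi .
\]

\begin{proposition}\label{prop:moving}
Let $\chi(t,m)$ be smooth, and suppose that $\chi\ge\chi_{\min}\ge0$, $|\chi_m|\le\Lambda_1$ and $|\chi_{mm}|\le\Lambda_2$ for $0\le m\le M(t)$. Put $W=\chi(t,\Phi)$. If $S\ne0$, suppose also that $W$ and $\chi_t(t,\Phi)$, $\chi_m(t,\Phi)$ vanish for large $\xi$, locally uniformly in $t$. Then
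\[
\ddt\int W\eta\dd\xi\le\int\Big[(\chi_t-\chi_mw)\,\eta+\tfrac12\chi_m\,\rho\,w^2\Big]\dd\xi-\chi_{\min}D[w]+\mathcal R ,
\]
where the derivatives of $\chi$ are evaluated at $(t,\Phi)$ and
\[
\mathcal R:=C\Lambda_1\Big(\|\rho\|_\infty D[w]+\sqrt{D[w]X}\Big)+C\Lambda_2X .
\]
\end{proposition}

\begin{proof}
Since $\partial_tW=\chi_t-\chi_mw$, we only need a lower bound for $\langle Ww,\cL w\rangle$. We insert in \eqref{eq:form} the identities
\[
\delta_hw\,\delta_h(Ww)=\tfrac12(W+W_h)(\delta_hw)^2+\tfrac12\delta_hW\,\delta_h(w^2),\qquad2ww_h=w^2+w_h^2-(\delta_hw)^2 .
\]
This gives
\begin{equation}\label{eq:split}
\begin{aligned}
\langle Ww,\cL w\rangle\ge{}&\chi_{\min}D[w]-\frac12\int w^2\,\cT W\dd\xi\\
&+\frac1{4\pi^2}\iint\kappa\,\delta_hW\,\delta_h(w^2)\dd\xi\dd h+\frac1{2\pi^2}\iint\frac{\delta_hW}{\sinh h}(\delta_hw)^2\dd\xi\dd h .
\end{aligned}
\end{equation}
We have $|\delta_hW|\le C\Lambda_1\|\rho\|_\infty|h|$. By \eqref{eq:Dbounds}, the last term is $O(\Lambda_1\|\rho\|_\infty D[w])$.

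Let $\Xi(\xi):=\int\kappa(h)(\delta_h\Phi)^2\dd h$. By Minkowski's inequality and Lemma~\ref{lem:log}(b), $\|\Xi\|_q\le C\|\rho\|_{2q}^2$. Since $w^2\le\rho^4+c^4$, the cases $q=3$ and $q=1$ give $\int w^2\,\Xi\le CX$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{eq:CS}
\iint\kappa\,|\delta_h\Phi|\,|\delta_h(w^2)|\dd\xi\dd h\le C\sqrt{D[w]X}.
\end{equation}
This bounds the third term of \eqref{eq:split} by $C\Lambda_1\sqrt{D[w]X}$.

It remains to treat the second term. By Taylor's formula, \eqref{eq:kernels} and $\rho=\cL\Phi$,
\[
\cT W=\chi_m\cT\Phi+O(\Lambda_2\Xi)=\chi_m\rho-\chi_m\cD\Phi+O(\Lambda_2\Xi).
\]
We apply \eqref{eq:kernels} with $G=\chi_mw^2\in H^1$, for which $|\delta_hG|\le\Lambda_1|\delta_h(w^2)|+\Lambda_2w^2|\delta_h\Phi|$. By \eqref{eq:CS},
\[
\Big|\int\chi_mw^2\,\cD\Phi\dd\xi\Big|\le C\Lambda_1\sqrt{D[w]X}+C\Lambda_2X .
\]
Hence $\int w^2\,\cT W=\int\chi_m\rho w^2+O(\mathcal R)$, and the proof is complete.
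\end{proof}

\section{Approximated equations and uniqueness}\label{sec:wp}

For a finite measure $g$, define the gain measure $G[g]$ on $(0,\infty)$ by
\[
\int\psi\dd G[g]=\iint\big(\psi(x+y)+\psi(|x-y|)\big)\,g(\mathrm dx)\,g(\mathrm dy),\qquad\psi(0)=0 .
\]
With $I_n=[1/n,n]$, we consider the cut-off equation
\begin{equation}\label{eq:cut}
\partial_tf_n=G[g_n]-4|g_n|\,g_n+S,\qquad g_n:=\one_{I_n}\,\omega f_n,\qquad f_n(0)=f_0 .
\end{equation}

\begin{proposition}\label{prop:exist}
Equation \eqref{eq:cut} has a global nonnegative solution. A subsequence of $(f_n)$ converges vaguely, locally uniformly in time, to a weak solution of \eqref{eq:main}.
\end{proposition}

\begin{proof}
We read $|g_n|$ as $\int\dd g_n$. The right side of \eqref{eq:cut} is then locally Lipschitz on the Banach space of signed measures with finite $\omega^2$-weighted total variation. The local solution is nonnegative, because $G$ preserves positivity and the loss term is $f_n$ times a bounded function. The measure $\mathsf e_n=\omega^2f_n$ satisfies \eqref{eq:weake} with kernel $K_\phi\one_{I_n\times I_n}$. Taking $\phi=1$ gives $|\mathsf e_n(t)|=E_0+Pt$, so the solution is global.

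Next take $\phi=1-\zeta(L^{-1}\log x)$, with $\zeta$ as in Lemma~\ref{lem:cos} and $L\ge1$. Then $[\phi]\le C/L$, and Lemma~\ref{lem:K} gives
\[
\mathsf e_n(t)\{|\log x|\ge2L\}\le(\mathsf e(0)+t\omega^2S)\{|\log x|\ge L\}+Ct(E_0+Pt)^2/L .
\]
So the measures $\mathsf e_n(t)$ are tight in $(0,\infty)$, uniformly in $n$ and locally uniformly in $t$. For $\phi\in C_c^2$, the functions $t\mapsto\int\phi\dd\mathsf e_n(t)$ are locally Lipschitz, uniformly in $n$. By the theorems of Prokhorov and Arzel\`a--Ascoli, a subsequence converges narrowly, locally uniformly in time. The products $\mathsf e_n(t)\otimes\mathsf e_n(t)$ then converge narrowly as well. Since $K_\phi$ is bounded and continuous, and the mass outside $I_n$ tends to zero, the limit satisfies \eqref{eq:weake}.
\end{proof}

\begin{proposition}\label{prop:unique}
Two weak solutions with the same $f_0$ and $S$ coincide.
\end{proposition}

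\begin{proof}
Let $\Psi=\Phi_1-\Phi_2$. By \eqref{eq:law},
\[
\partial_t\Psi=-(\rho_1^2-\rho_2^2)=-(\rho_1+\rho_2)(\cD\Psi+\cT\Psi),\qquad\Psi(0)=0 .
\]
Since $\rho_1^2,\rho_2^2$ are bounded in $H^1$ locally in time, $\Psi$ is locally Lipschitz with values in $H^1$. We use $-2(x+y)x\le y^2/2$ and \eqref{eq:Dbounds} to obtain
\begin{align*}
\ddt D[\Psi]&=-2\int(\rho_1+\rho_2)(\cD\Psi+\cT\Psi)\,\cD\Psi\dd\xi\\
&\le\tfrac12\|\rho_1+\rho_2\|_\infty\|\cT\Psi\|_2^2\le CM(t)\,D[\Psi].
\end{align*}
By Gronwall's lemma, $D[\Psi]=0$, so $\Psi=0$. Hence $u_1=u_2$, and $f_1=f_2$ by \eqref{eq:inv}.
\end{proof}

\section{Convergence to the Kolmogorov--Zakharov state}\label{sec:conv}

In this section $S\ne0$.

\subsection{The stationary solution}

\begin{proposition}\label{prop:stat}
Theorem~\ref{thm:KZ}(i) holds, and $\int(1-\cos k\omega)\dd g_*=v_*(k)$.
\end{proposition}

\begin{proof}
\step{Step 1: Existence.}
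Let $q(k)=|S|^{-1}\int\cos k\omega\dd S$, so that $\sigma=|S|(1-q)$. Since $\sum a_n=1$, the measure $g_*$ is finite, and
\[
\int(1-\cos k\omega)\dd g_*=\sqrt{|S|/2}\,\sum_{n\ge1}a_n(1-q^n)=\sqrt{|S|(1-q)/2}=v_*(k).
\]
By \eqref{eq:square}, the stationary equation holds for $\psi=1-\cos k\omega$. By \eqref{eq:inv} and Fubini's theorem, it holds for all $\psi\in C_c^2((0,\infty))$.

\step{Step 2: Uniqueness.}
Let $f$ be any stationary solution. Cutting off $1-\cos k\omega$ smoothly at the scales $1/n$ and $n$ gives test functions that are bounded in $W^{2,\infty}$. By \eqref{eq:Delta}, \eqref{eq:square} and dominated convergence, $2v^2=\sigma$. Since $v\ge0$, we get $v=v_*$, and hence $g=g_*$.

\step{Step 3: The tail.}
We have $v_*(k)\le\frac12\sqrt P\,k$ and $v_*(k)/k\to\frac12\sqrt P$ as $k\to0$. Also $\int_0^\infty(1-\cos kx)x^{-2}\dd x=\pi k/2$. For $\psi\in C_c^\infty((0,\infty))$, as $R\to\infty$,
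\[
R\int\psi(\omega/R)\dd g_*=\int\check\psi(k)\,Rv_*(k/R)\dd k\longrightarrow\frac{\sqrt P}2\int k\,\check\psi(k)\dd k=\frac{\sqrt P}\pi\int\frac{\psi(x)}{x^2}\dd x .
\]
Approximating $x\one_{[1,\lambda]}(x)$ from above and below gives the stated limit.

Suppose now that $S\in C_c^\infty((0,\infty))$. Then $q$ is a Schwartz function, each $p_n$ is a probability density, and $\sigma(k)/k^2$ is smooth and positive on $[0,\infty)$. Therefore $F(k):=\int\cos k\omega\dd g_*=\sqrt{|S|/2}-v_*(k)$ is smooth on $[0,\infty)$ and decays rapidly with all its derivatives. Moreover $F'(0)=-\frac12\sqrt P$. Four integrations by parts give
\[
g_*(\omega)=\frac2\pi\int_0^\infty F(k)\cos k\omega\dd k=\frac{\sqrt P}\pi\,\omega^{-2}+O(\omega^{-4}).\qedhere
\]
\end{proof}

\subsection{Convergence for all finite-energy data}

\begin{proposition}\label{prop:conv}
Every weak solution satisfies $\int W_{1/8,0}\,\eta(t)\dd\xi\to0$ and $f(t)\to f_*$ vaguely as $t\to\infty$.
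\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bounded}, $H(t):=\int W_{1/8,0}\,\eta\dd\xi$ is nonincreasing, and $\int\gamma\,w(t_n)^2\dd\xi\to0$ along some sequence $t_n\to\infty$. By \eqref{eq:eta}, $\int_{-L}^L\eta(t_n)\dd\xi\to0$ for each $L>0$. The same proposition, applied with other weights, controls the two tails:
\[
\int_{-\infty}^{-L}\eta(t)\dd\xi\le2\int W_{1/8,L}\,\eta(0)\dd\xi,\qquad
\int_L^\infty W_{1/8,0}\,\eta(t)\dd\xi\le2e^{-L/16}\int W_{1/16,0}\,\eta(0)\dd\xi .
\]
Both right sides are independent of $t$ and tend to zero as $L\to\infty$. Hence $H(t_n)\to0$, and so $H(t)\to0$. In the variable $k$, this implies
\[
\int_0^\infty|v-v_*|^3\min(1,k^{1/8})\,\frac{\mathrm dk}{k^4}\longrightarrow0 .
\]
For $\psi\in C_c^\infty((0,\infty))$, H\"older's inequality gives $\int\psi\dd(g(t)-g_*)=\int\check\psi\,(v-v_*)\dd k\to0$. Since the measures are nonnegative, the convergence is vague.
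\end{proof}

\subsection{Strong convergence}

\begin{proposition}\label{prop:strong}
Theorem~\ref{thm:KZ}(iv) holds.
\end{proposition}

\begin{proof}
Let $S$ be supported in $[0,b]$, and write $N(t)=|g(t)|$. Since $S$ has a density, $N_*:=|g_*|$ satisfies $|S|=2N_*^2$. For a function $g$,
\begin{equation}\label{eq:gain}
G[g](x)=2\int_0^{x/2}g(y)g(x-y)\dd y+2\int_0^\infty g(y)g(x+y)\dd y .
\end{equation}

\step{Step 1: A uniform bound.}
The function $g_n$ from \eqref{eq:cut} solves $\partial_tg_n=x(G[g_n]-4|g_n|g_n+S)$ on $I_n$. This equation is locally well posed in $L^\infty(I_n)$. Let $K(t)=\|g_n(t)\|_\infty$. By \eqref{eq:gain}, $G[g_n](x)\le2K\big(2|g_n|-\int_{x/2}^\infty g_n\big)$. Therefore
\[
\partial_tg_n(x)\le4x|g_n|\,\big(K-g_n(x)\big)+b\,\Big(\|S\|_\infty-2K\int_b^\infty g_n\Big)_+ .
\]
It follows that the upper right derivative of $K$ is at most the last term. In particular, $K(t)\le\|\omega f_0\|_\infty+bt\|S\|_\infty$.

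Since $g_*((b,\infty))>0$, Proposition~\ref{prop:conv} provides $\eps,t_1>0$ and $\psi\in C_c^2((b,\infty))$, $0\le\psi\le1$, with $\int\psi\dd g(t)\ge2\eps$ for $t\ge t_1$. Given $T$, Propositions~\ref{prop:exist} and~\ref{prop:unique} show that $\int_b^\infty g_n\ge\eps$ on $[t_1,T]$ for large $n$ in the subsequence. Hence, on $[0,T]$,
\[
K\le\max\Big(\|\omega f_0\|_\infty+bt_1\|S\|_\infty,\ \frac{\|S\|_\infty}{2\eps}\Big).
\]
Passing to the limit, we get $\sup_t\|g(t)\|_\infty<\infty$.

\step{Step 2: Convergence of the wave action.}
Step 1 controls $g(t)$ near $\omega=0$. By Proposition~\ref{prop:bounded}, $\int_{-1}^\infty e^{-\xi/8}\rho^3\dd\xi$ is bounded in time. Lemma~\ref{lem:log}(b) and H\"older's inequality give, for $R\ge1$,
\[
\int_R^\infty g(t)\dd\omega\le C\int_{\log R-1}^\infty e^{-\xi}\rho\dd\xi\le CR^{-1/2}.
\]
Together with vague convergence, this shows that $N(t)\to N_*$.

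\step{Step 3: Conclusion.}
By \eqref{eq:weak}, $g$ has a representative such that, for almost every $x$,
\[
\partial_tg=x\,\big(G[g]+S-4N(t)g\big).
\]
Let $\underline g(x)=\liminf_{t\to\infty}g(t,x)$ and $\underline N=\int\underline g\le N_*$. By Fatou's lemma, $\liminf_tG[g(t)]\ge G[\underline g]$. The differential equation and Step 2 then give $4N_*\underline g\ge G[\underline g]+S$. We integrate in $x$ and obtain
\[
4N_*\underline N\ge2\underline N^2+2N_*^2 ,
\]
which forces $\underline N=N_*$. By dominated convergence, $\int(\underline g-g(t))_+\to0$. Since $N(t)\to\underline N$, it follows that $g(t)\to\underline g$ in $L^1$. Proposition~\ref{prop:conv} identifies $\underline g$ with $g_*$.
\end{proof}

\section{Propagation of the energy toward infinite frequency}\label{sec:front}

Constants in this section may depend on $f_0$ and $S$. Write $Y(t)=\int\rho^3\dd\xi$ and $D_0(t)=D[\rho^2]$. Since $\cT$ is skew-symmetric, \eqref{eq:law} gives
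\begin{equation}\label{eq:Y}
\frac13\ddt Y=-D_0+\int\rho^2\,\cL\Sigma\dd\xi .
\end{equation}

\subsection{The forced case}

\begin{proposition}\label{prop:forced}
If $S\ne0$, then $\|\rho(T)-c\,\one_{(0,cT)}\|_1=o(T)$ as $T\to\infty$.
\end{proposition}

\begin{proof}
\step{Step 1: A priori bounds.}
By Lemma~\ref{lem:log}, $\cL\Sigma\ge0$ and $\int\cL\Sigma=c^2$. Since $\Phi\ge0$, \eqref{eq:law} gives $\int_0^t\rho^2(s,\xi)\dd s\le M(t)$ for every $\xi$. Thus \eqref{eq:Y} implies $Y(t)+3\int_0^tD_0\le Y(0)+3c^2M(t)$. For $T\ge1$ and $t\le T$, we deduce
\[
Y\le CT,\qquad\int\rho^2\dd\xi\le\sqrt{MY}\le CT,\qquad\|\rho\|_\infty\le CT^{1/3},\qquad\int_0^T\big(D_0+D[w]\big)\dd t\le CT .
\]
By Lemma~\ref{lem:log}(d), $\int\rho^6\le Y\|\rho\|_\infty^3\le CY^{10/7}D_0^{3/7}$. Hence $\int_0^TX\dd t\le CT^{17/7}$.

\step{Step 2: The entropy behind the front.}
Fix $0<\delta<c^2/3$. Let $\chi_0$ be smooth and nondecreasing, with $\chi_0=0$ on $(-\infty,\delta]$ and $\chi_0=1$ on $[2\delta,\infty)$. We apply Proposition~\ref{prop:moving} with
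\[
\chi(t,m)=\chi_0\Big(\frac{M(t)-m}T\Big).
\]
This is allowed because $n:=M(t)-\Phi$ tends to zero as $\xi\to\infty$, locally uniformly in $t$, by narrow continuity. Here $\Lambda_1\le C_\delta/T$ and $\Lambda_2\le C_\delta/T^2$. Step 1 gives
\[
\int_0^T\mathcal R\dd t\le C_\delta\big(T^{1/3}+T^{5/7}+T^{3/7}\big)=o(T).
\]
The main term in Proposition~\ref{prop:moving} is
\[
\frac1T\int\chi_0'(n/T)\Big[(c^2-\Sigma)\,\eta+\rho^2\eta-\tfrac12\rho w^2\Big]\dd\xi\le\frac{C_\delta}T\int_{\{n\ge\delta T\}}(c^2-\Sigma)\,\eta\dd\xi ,
\]
by the last inequality in \eqref{eq:eta}.

Let $\eps_L=\sup_{\xi>L}(c^2-\Sigma)$, which tends to zero as $L\to\infty$. Take $L$ and $T$ so large that $\eps_L\le\delta/4$ and $M(0)\le\delta T/4$. By Proposition~\ref{prop:bounded}, $\int_{-\infty}^L\eta\le C_L$ for all times. Next,
\[
n(t,\xi)=n(0,\xi)+t\,(c^2-\Sigma(\xi))+\int_0^t\rho^2(s,\xi)\dd s .
\]
So $\int_0^T\rho^2\dd s\ge\delta T/2$ on the set $\{\xi>L:n(t,\xi)\ge\delta T\}$. By Step 1, this set has measure at most $C_\delta T$. Since $\eta\le\rho^3+c^3$, the main term is at most $C_\delta(C_L/T+\eps_L)$.

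The weight vanishes at $t=0$. We integrate over $[0,T]$, and let $T\to\infty$ and then $L\to\infty$. We obtain
\begin{equation}\label{eq:behind}
\int_{\{n(T,\xi)\ge2\delta T\}}|\rho(T)-\rho_*|^3\dd\xi=o(T).
\end{equation}

\step{Step 3: The position of the front.}
By Proposition~\ref{prop:bounded}, $\int_0^\infty\!\int_0^1w^2\dd\xi\dd t<\infty$. Hence \eqref{eq:law} gives $\int_0^1\Phi(T)\dd\xi\le CT^{1/2}$. Since $\|\Phi-\Theta\|_\infty\le CT^{1/3}$ and $\Theta$ is nondecreasing, $\Theta(T,0)=o(T)$.

Choose $\xi_T$ with $\Theta(T,\xi_T)=M(T)-3\delta T$. For large $T$ we have $\xi_T>0$, and $n(T,\cdot)\ge2\delta T$ on $(-\infty,\xi_T]$. By \eqref{eq:behind}, H\"older's inequality and $\rho_*(+\infty)=c$,
\[
\int_0^{\xi_T}|\rho(T)-c|\dd\xi=o(T+\xi_T).
\]
Since $\int_0^{\xi_T}\rho(T)\dd\xi=(c^2-3\delta)T+o(T)$, we find $c\,\xi_T=(c^2-3\delta)T+o(T)$. Therefore $\|\rho(T)-c\one_{(0,cT)}\|_1\le6\delta T+o(T)$, and $\delta$ is arbitrary.
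\end{proof}

\subsection{The unforced case}

\begin{proposition}\label{prop:free}
If $S=0$, then $\big\|\rho(T)-\frac\xi{2T}\one_{(0,2\sqrt{MT})}\big\|_1\to0$ as $T\to\infty$.
\end{proposition}

\begin{proof}
Here $M$ is constant, and we may assume $M>0$. Also $w=\rho^2$, $\eta=\rho^3/3$ and $X=\int\rho^6$.

\step{Step 1: Decay.}
By Lemma~\ref{lem:log}(d), $Y\le M\|\rho\|_\infty^2\le C(YD_0)^{2/7}$. So \eqref{eq:Y} gives $\ddt Y=-3D_0\le-Y^{5/2}/C$. Hence $Y\to0$, and $\|\rho\|_\infty\to0$ by Lemma~\ref{lem:log}(b).

We apply Proposition~\ref{prop:moving} with $\chi=2M-m$. The quantity $Z=\int(2M-\Phi)\eta\dd\xi$ lies between $MY/3$ and $2MY/3$. Using $X\le\|\rho\|_\infty\int\rho^5$, we get
\[
\ddt Z\le-\frac16\int\rho^5\dd\xi-MD_0+C\|\rho\|_\infty D_0+C\|\rho\|_\infty^{1/2}\Big(D_0+\int\rho^5\dd\xi\Big).
\]
For large $t$, therefore, $\ddt Z\le-\frac1{12}\int\rho^5\le-Y^2/(12M)$. It follows that
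\begin{equation}\label{eq:decay}
Y(t)+\int_t^\infty\Big(D_0+\int\rho^5\dd\xi\Big)\dd s\le\frac Ct,\qquad\int_t^\infty X\dd s=o(1/t).
\end{equation}
In particular, $\int_t^\infty\mathcal R\dd s=o(1/t)$ for fixed $\Lambda_1,\Lambda_2$. We also note that, by Lemma~\ref{lem:log}(b), every Lipschitz function $F$ satisfies
\begin{equation}\label{eq:change}
\int F(\Phi)\rho\dd\xi=\int F(\Theta)\rho\dd\xi+o(1)=\int_0^MF(m)\dd m+o(1).
\end{equation}
The error is uniform over functions $F$ with a given Lipschitz constant.

\step{Step 2: A sharp bound on $\int\rho^2$.}
Fix $y>0$ and $0<\eps<1$. Let $\chi_0$ be smooth and nonincreasing, with $\chi_0=1$ on $(-\infty,-\eps]$ and $\chi_0=0$ on $[0,\infty)$. We apply Proposition~\ref{prop:moving} on $[\eps T,T]$ with
\[
\chi(t,m)=\chi_0\big(m-y(t/T-\eps)\big).
\]
The weight vanishes at $t=\eps T$. By \eqref{eq:change}, the main term is
\[
\int|\chi_0'|\,\rho\,\Big(\frac{y\rho^2}{3T}-\frac{\rho^4}6\Big)\dd\xi\le\frac{y^2}{6T^2}\int|\chi_0'|\,\rho\dd\xi\le\frac{y^2+o(1)}{6T^2}.
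\]
Set $\nu_T(m):=T\int_{\{\Phi(T)\le m\}}\rho(T)^3\dd\xi$. Integrating in time gives $\nu_T((1-\eps)y-\eps)\le y^2/2+o(1)$. Since $y$ and $\eps$ are arbitrary,
\[
\limsup_{T\to\infty}\nu_T(m)\le\frac{m^2}2\qquad\text{for all }m\ge0 .
\]
Let $F(m)=(m+\eps)^{-1/2}$. Since $\nu_T$ is bounded by \eqref{eq:decay}, Fatou's lemma gives
\[
T\int F(\Phi)\rho^3\dd\xi=F(M)\nu_T(M)+\int_0^M|F'|\,\nu_T\dd m\le\int_0^MmF(m)\dd m+o(1).
\]
We combine this with $2\sqrt T\rho^2\le TF(\Phi)\rho^3+\rho/F(\Phi)$ and \eqref{eq:change}. Letting $\eps\to0$, we obtain
\begin{equation}\label{eq:L2}
\limsup_{T\to\infty}\sqrt T\int\rho(T)^2\dd\xi\le\tfrac23M^{3/2}.
\end{equation}

\step{Step 3: An upper bound on the cumulative energy.}
Fix $a\ge0$ and $\eps>0$. Let $\zeta\ge0$ be smooth and supported in $(-\eps,0)$, with $\int\zeta=1$. Put $\zeta_T(t,\xi)=T^{-1/2}\zeta(T^{-1/2}\xi-at/T)$. We use \eqref{eq:law}, replace $\Phi$ by $\Theta$ in the term containing $\partial_t\zeta_T$, and integrate by parts. This gives
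\[
\ddt\int\zeta_T\Phi\dd\xi\le\int\zeta_T\Big(\frac{a\rho}{\sqrt T}-\rho^2\Big)\dd\xi+\frac{C\|\rho\|_\infty}T\le\frac{a^2}{4T}+\frac{C\|\rho\|_\infty}T .
\]
At $t=0$ the integral $\int\zeta_T\Phi$ is $o(1)$, because $\Phi(0,-\infty)=0$. We integrate over $[0,T]$ and use the monotonicity of $\Theta$ to get $\Theta(T,(a-\eps)\sqrt T)\le a^2/4+o(1)$. Thus $\Theta_T(y):=\Theta(T,\sqrt Ty)$ satisfies
\begin{equation}\label{eq:upper}
\limsup_{T\to\infty}\Theta_T(y)\le\Theta_\infty(y):=\min(y_+^2/4,M)\qquad\text{for all }y\in\R .
\end{equation}

\step{Step 4: Conclusion.}
By \eqref{eq:law} and \eqref{eq:L2},
\[
\int\big(\Phi(0)-\Phi(T)\big)\dd\xi=\int_0^T\!\!\int\rho^2\dd\xi\dd t\le\big(\tfrac43M^{3/2}+o(1)\big)\sqrt T .
\]
The integrand on the left is nonnegative. We restrict it to $0<\xi<2\sqrt{MT}$ and rescale. Since $\Phi(0,+\infty)=M$, we find
\[
\limsup_{T\to\infty}\int_0^{2\sqrt M}(M-\Theta_T)\dd y\le\tfrac43M^{3/2}=\int_0^{2\sqrt M}(M-\Theta_\infty)\dd y .
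\]
Together with \eqref{eq:upper}, this gives $\Theta_T\to\Theta_\infty$ in $L^1(0,2\sqrt M)$. The functions $\Theta_T$ are nondecreasing with values in $[0,M]$, so the convergence holds at every point of $\R$. Hence $\sqrt T\rho(T,\sqrt Ty)$ converges to $\frac y2\one_{(0,2\sqrt M)}$ in the sense of distributions. The squared $L^2$ norm of the limit is $\frac23M^{3/2}$, so by \eqref{eq:L2} the convergence is strong in $L^2$. All these functions are nonnegative with integral $M$, so it is also strong in $L^1$.
\end{proof}

\section{Proof of Theorems \ref{thm:wp}, \ref{thm:KZ} and \ref{thm:front}}

Theorem~\ref{thm:wp} follows from Lemma~\ref{lem:cos} and Propositions~\ref{prop:exist} and~\ref{prop:unique}. The four parts of Theorem~\ref{thm:KZ} are Propositions~\ref{prop:stat}, \ref{prop:conv}, \ref{prop:power} and~\ref{prop:strong}.

For Theorem~\ref{thm:front}, it remains to pass from $\rho$ to the energy in a band. Let $\bar\rho(t)$ be the profile in Proposition~\ref{prop:forced} or~\ref{prop:free}. Then $\|\bar\rho\|_1\le M(t)$ and $\|\rho-\bar\rho\|_1=o(M(t))$. Also $\|\delta_h\bar\rho\|_1=o(M(t))$ for each fixed $h$. With $\widetilde B(\xi)=B(-\xi)$ and $j=(\log\lambda)^{-1}\one_{[-\log\lambda,0]}$, we have
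\[
\rho=\widetilde B*\mu,\qquad\pi^2\mathcal E_\lambda(t,e^\xi)=(j*\mu(t))(\xi).
\]
Wiener's theorem states that the translates of a function in $L^1(\R)$ whose Fourier transform has no zero span a dense subspace \cite[Chapter 9]{Rud}. By Lemma~\ref{lem:log}(c), for each $\eps>0$ there is thus $\alpha\in L^1$ with $\|j-\alpha*\widetilde B\|_1<\eps$. In particular, $|\int\alpha-1|<\eps$. Therefore
\[
\|j*\mu-\bar\rho\|_1\le\eps M(t)+\|\alpha\|_1\|\rho-\bar\rho\|_1+\|\alpha*\bar\rho-\bar\rho\|_1\le2\eps M(t)+o(M(t)).
\]
We let $\eps\to0$, divide by $\pi^2$, and recall that $c=\pi\sqrt P$ and $M(t)=\pi^2(E_0+Pt)$. This proves both parts of Theorem~\ref{thm:front}.\qed

\end{document}
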